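\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbf B}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\unc}{unc}
\DeclareMathOperator{\wind}{wind}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Gersho's conjecture in normed planes]{Gersho's conjecture and Fejes T\'oth's moment theorem in normed planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
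Gersho's conjecture predicts that the best approximation of a uniform distribution by many points is asymptotically achieved by a tiling with congruent cells. In the Euclidean plane this follows from the moment theorem of L. Fejes T\'oth. We prove it in every normed plane: for any norm and any exponent $r>0$, some lattice asymptotically minimizes the mean $r$th power of the distance to the nearest point. More generally, we obtain a sharp moment theorem for every norm and every nondecreasing function of the distance. Both results follow from a comparison of an arbitrary set of $n$ points with $2n-2$ lattices, valid at all distances simultaneously. As a further application, we remove the assumption of threefold rotational symmetry from a theorem of Bezdek and L\'angi on densest soft packings.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about placing points in a planar region so that the rest of the region is, on average, close to them. A \emph{convex disk} is a compact, convex subset of $\R^2$ with interior points. We fix a convex disk $M$ symmetric about the origin $o$, and write $\|\cdot\|$ for the norm whose unit disk is $M$, and $d(z,X)$ for the distance of a point $z$ from a nonempty set $X$ in this norm. For a nondecreasing function $f:[0,\infty)\to[0,\infty)$, the \emph{moment} of a convex disk $D$ with respect to $X$ is
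\[
I_f(D,X)=\int_D f(d(z,X))\,dz .
\]
If $f(t)=t^r$, we write $I_r$ for $I_f$. Minimizing $I_r(D,X)$ over sets of $n$ points is known as the \emph{quantization problem}. By Zador's theorem \cite[Theorem 6.2]{GL}, for $r\geq 1$ the asymptotic error for any probability density with a finite moment of some order greater than $r$ is determined by a single constant, the \emph{quantization coefficient}
\[
Q_r(M)=\lim_{n\to\infty} n^{r/2}\inf_{\card X\leq n} I_r([0,1]^2,X).
\]

In 1979 Gersho \cite{Gersho} conjectured that, in any dimension, the corresponding Euclidean constant is attained by a tiling with congruent cells. In the plane this is a consequence of the moment theorem of L. Fejes T\'oth \cite[Section 3.8]{Lagerungen} (see also \cite{Gruber, Newman}): if the norm is Euclidean and $D$ has at most six sides, then $I_f(D,X)$ is at least $n$ times the moment of a regular hexagon of area $\area(D)/n$ about its center. In Euclidean spaces of higher dimension the conjecture is open. Recent progress concerns local optimality \cite{AI} and optimality among lattices \cite{BCR, Liu, Luo}.

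Quantization coefficients and their lattice counterparts are studied for arbitrary norms in the book of Graf and Luschgy \cite[Section 8]{GL}. In this setting already the planar problem, which we state in its stronger, lattice form, has remained open.

\begin{question}\label{ques:main}
Is the quantization coefficient $Q_r(M)$ attained by a lattice for every $M$ and every $r$?
\end{question}

As far as we know, the answer was known only if $M$ is an ellipse, or if $M$ is a parallelogram or a hexagon, in which case the tiling by translates of $M$ is trivially optimal. The difficulty is that the Voronoi cells of a general norm have curved sides and need not be convex.

Several related results do hold in every normed plane. Lattices give a densest packing and a thinnest covering by translates of $M$ \cite{LFT, Rogers}. G. Fejes T\'oth \cite{GFT} determined the largest part of the plane that can be covered by translates of $M$ of given density, which is the moment problem for a function $f$ with a single jump. Bezdek and L\'angi proved that lattices maximize the density of a packing relative to its outer parallel domain \cite{BL2} and, if $M$ has threefold rotational symmetry, also its soft density \cite{BL1}. These problems involve disks of one or two radii, while a moment depends on all radii at once.

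\begin{definition}\label{defn:lattice}
For a lattice $L\subset\R^2$ with fundamental parallelogram $P$, let $I_f(L)=I_f(P,L)$, and for $t>0$ let
\[
\cov(L,t)=\area\big(P\cap(L+tM)\big),\qquad \unc(L,t)=\det L-\cov(L,t).
\]
We set $m_f(a)=\inf\{I_f(L):\det L=a\}$, and denote by $\widehat m_f$ the largest convex function on $(0,\infty)$ not exceeding $m_f$.
\end{definition}

The following theorem answers Question~\ref{ques:main}.

\begin{theorem}\label{thm:Gersho}
For any normed plane and any $r>0$ there is a lattice $L$ with $\det L=1$ such that every convex disk $D$ of unit area satisfies
\[
\lim_{n\to\infty} n^{r/2}\inf_{\card X\leq n} I_r(D,X)=I_r(L).
\]
\end{theorem}

It is a consequence of the next result, which extends the moment theorem to normed planes.

\begin{theorem}\label{thm:moment}
In any normed plane, let $D$ be a convex disk of area $a$, and let $f:[0,\infty)\to[0,\infty)$ be nondecreasing. Then
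\begin{equation}\label{eq:limit}
\lim_{n\to\infty}\frac1n\inf_{\card X\leq n} I_f(\sqrt n\,D,X)=\widehat m_f(a).
\end{equation}
If $D$ is a triangle, a quadrilateral or a centrally symmetric hexagon, then every set $X$ of $n$ points satisfies
\begin{equation}\label{eq:finite}
I_f(D,X)\geq n\,\widehat m_f\left(\frac an\right).
\end{equation}
\end{theorem}

The geometric statement behind these theorems does not involve $f$.

\begin{theorem}\label{thm:comparison}
In any normed plane, let $X$ be a set of $n\geq2$ points, let $\rho>0$, and set $\Omega=\conv(X)+\rho M$. Then there are lattices $L_1,\ldots,L_{2n-2}$ such that
\begin{align}
\area(X+tM)&\leq \area(tM)+\frac12\sum_{j=1}^{2n-2}\cov(L_j,t) &&\text{for all } 0<t\leq\rho,\label{eq:cov}\\
\area\big(\Omega\setminus(X+tM)\big)&\geq \frac12\sum_{j=1}^{2n-2}\unc(L_j,t) &&\text{for all } t\geq\rho.\label{eq:unc}
\end{align}
\end{theorem}

Our strategy has parallels in the work of L\'angi and Wang \cite{LW} on the honeycomb problem in normed planes. They compare each cell of a convex tiling with a model polygon fitted to the norm. They average by Euler's formula and a supporting line, and they turn the best model into a lattice tiling by central symmetry, using the theorems of Dowker \cite{Dowker}. Since our cells are not convex, we work with the gaps between the disks $x+\rho M$ instead. The model is a gap bounded by three translates of $\rho M$. Such a gap and its reflection are the gaps of a lattice arrangement, and Euler's formula, in the form of an angle count, gives the number $2n-2$. To subdivide the gaps we use the geodesic triangulations of Chazelle et al.\ \cite{Chazelle} and the pseudo-triangulations of Pocchiola and Vegter \cite{PV}, adapted to overlapping disks. The main new step is Lemma~\ref{lem:rounding}, which finds a model inside every pseudo-triangle without widening its corners.

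In Section~\ref{sec:reduction} we deduce Theorems~\ref{thm:Gersho} and \ref{thm:moment} from Theorem~\ref{thm:comparison}. Sections~\ref{sec:covered} and \ref{sec:uncovered} treat the part of $\Omega$ covered by $X+\rho M$ and the part left uncovered, respectively, and in Section~\ref{sec:proof} we combine them to prove Theorem~\ref{thm:comparison}. Section~\ref{sec:soft} contains the application to soft packings, and Section~\ref{sec:remark} a closing remark.

We write $\inter$, $\cl$, $\bd$ and $\conv$ for interior, closure, boundary and convex hull, $\BB^2$ for the Euclidean unit disk, and $x\wedge y$ for the determinant of the vectors $x,y$. We set $u(\theta)=(\cos\theta,\sin\theta)$, so that $u(\alpha)\wedge u(\beta)=\sin(\beta-\alpha)$. A \emph{circle} always means a circle of the norm.

\section{Proof of Theorems~\ref{thm:Gersho} and \ref{thm:moment}}\label{sec:reduction}

For $f(t)=t^r$ the function $m_f(a)=m_f(1)a^{1+r/2}$ is convex, and so it equals $\widehat m_f$. A lattice of determinant $1$ with a very short vector lies on widely spaced parallel lines, and hence has a large moment. Thus $m_f(1)$ is attained, by Mahler's compactness theorem, and Theorem~\ref{thm:Gersho} follows from (\ref{eq:limit}) by scaling.

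We now prove Theorem~\ref{thm:moment}, assuming Theorem~\ref{thm:comparison}. If $f$ is constant on $(0,\infty)$ the statement is trivial, so let $f(0+)<f(\infty)\leq\infty$. The Legendre transform of $m_f$ is
\[
W(\lambda)=\sup_L\big(\lambda\det L-I_f(L)\big).
\]
Shrinking a lattice shows that $W\geq0$. Moreover, $W(\lambda)=0$ for $\lambda\leq f(0+)$, and $W(\lambda)=\infty$ for $\lambda>f(\infty)$. Since $W$ is convex, it follows that
\begin{equation}\label{eq:Legendre}
\widehat m_f(a)=\sup\{\lambda a-W(\lambda): f(0+)<\lambda<f(\infty)\}.
\end{equation}

Fix $\lambda$ in this range, and let $g=\lambda-f$. There is some $\rho>0$ such that $g\geq0$ on $[0,\rho)$ and $g\leq0$ on $(\rho,\infty)$. For $\tau>0$, the set $\{g>\tau\}$ is empty or an interval from $0$ to some $t\leq\rho$, and $\{g<-\tau\}$ is empty or a half line starting at some $t\geq\rho$. We apply (\ref{eq:cov}) and (\ref{eq:unc}), respectively, with these values of $t$, integrate with respect to $\tau$, and subtract. This gives
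\begin{equation}\label{eq:Lagrange}
\int_\Omega g(d(z,X))\,dz\leq\int_{\rho M}g(\|z\|)\,dz+(n-1)W(\lambda).
\end{equation}

Next, let $k\geq1$, and let $X$ have at most $n$ points. Add to $X$ a set of $O(k)$ points of $\bd(kD)$ such that every point of $\bd(kD)$ is within distance $\rho$ of one of them, and delete the points outside $kD+\rho M$. This does not increase $d(z,X)$ for any $z\in kD$, because the segment from $z$ to a deleted point crosses $\bd(kD)$ at distance more than $\rho$ from that point. For the new set we have $kD\subseteq\Omega\subseteq kD+2\rho M$, and the distance function is at most $3\rho$ on $\Omega\setminus kD$. Hence (\ref{eq:Lagrange}) implies, for the original set $X$, that
\begin{equation}\label{eq:lower}
I_f(kD,X)\geq\lambda k^2\area(D)-nW(\lambda)-O(k),
\end{equation}
where the implied constant depends only on $M$, $f$, $\lambda$ and $D$. With $k=\sqrt n$, this and (\ref{eq:Legendre}) give the lower bound in (\ref{eq:limit}).

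For the upper bound, note that $\widehat m_f(a)$ is the infimum of $\tau I_f(L)+(1-\tau)I_f(L')$ over all lattices $L,L'$ and $\tau\in[0,1]$ with $\tau\det L+(1-\tau)\det L'=a$. Given such a choice, cut $D$ by a line into parts $D'$ and $D''$ of areas $\tau\det L$ and $(1-\tau)\det L'$. Take the points of $L$ in $\sqrt n\,D'$ and those of $L'$ in $\sqrt n\,D''$, omitting the ones within a suitable constant distance of the boundaries of these sets. We obtain at most $n$ points. For large $n$ their distance function is uniformly bounded on $\sqrt n\,D$, and outside a set of area $O(\sqrt n)$ it equals that of $L$ or $L'$, respectively. So the moment is $n\big(\tau I_f(L)+(1-\tau)I_f(L')\big)+O(\sqrt n)$, which proves (\ref{eq:limit}).

Finally, if $D$ is a triangle, a quadrilateral or a centrally symmetric hexagon, then translates of $D$ and $-D$ tile the plane, and $N=k^2/a+O(k)$ tiles meet the square $[0,k]^2$. Translations and point reflections are isometries, so we may attach an isometric copy of $X$ to each of these tiles. Applying (\ref{eq:lower}) to the square and the union of the copies, we get
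\[
N I_f(D,X)\geq\lambda k^2-nNW(\lambda)-O(k).
\]
Letting $k\to\infty$ yields $I_f(D,X)\geq\lambda a-nW(\lambda)$, and (\ref{eq:finite}) follows from (\ref{eq:Legendre}). \qed

\section{Results about the covered region}\label{sec:covered}

In this section and the next we assume that $\rho=1$, and that $\bd M$ is a $C^2$ curve of positive curvature. Let $p(\theta)$ be the point of $\bd M$ where the counterclockwise tangent has direction $u(\theta)$. Then
\[
p(\theta+\pi)=-p(\theta),\qquad p'(\theta)=\mu(\theta)u(\theta),
\]
where the radius of curvature $\mu$ is positive, continuous and $\pi$-periodic. We use two standard facts about smooth, strictly convex norms (see \cite{MSW}). Two distinct circles have at most two common points. The gradient of the norm is odd, and maps every circle centered at $o$ homeomorphically, preserving the cyclic order, onto the boundary of the strictly convex polar of $M$.

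\subsection{Lenses and lattices}

For $v\neq o$, let
\[
B(v)=\{z:\|z-v\|=\|z\|\},\qquad E(v)=\{z:\|z-v\|<\|z\|\}.
\]
For $R>\|v\|/2$ the bisector $B(v)$ has exactly two points of norm $R$. They are symmetric about $v/2$ and are separated by the line through $o$ and $v$. Thus $B(v)$ has a continuous parametrization $b(s)$, $s\in\R$, with
\[
\|b(s)\|=\|v\|/2+|s|,\qquad b(-s)=v-b(s).
\]
If $\|w\|=1$, then $\tau\mapsto\|\tau w-v\|-\tau$ is nonincreasing, and by strict convexity it has at most one zero. Hence a ray from $o$ meets $B(v)$ at most once, and meets $E(v)$ exactly in its part beyond that point. The \emph{shadow} of a subset of $B(v)$ is the union of these parts over the rays through the subset.

Let $J=[\alpha,\beta]$ with $0\leq\beta-\alpha<\pi$. We denote by $S(J)$ the convex cone spanned by $p(\alpha)$ and $p(\beta)$, and set $\omega(J)=\area(M\cap S(J))$. For $R,t>0$ we define
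\[
A_t(J,R)=\area\big(tM\cap S(J)\cap E(v)\big),\quad\text{where } v=R\big(p(\alpha)+p(\beta)\big).
\]
These areas depend only on $J$ modulo $\pi$. The points of $B(v)$ of norm at most $R$ form an arc from $Rp(\alpha)$ through $v/2$ to $Rp(\beta)$, and $S(J)\cap E(v)$ is its shadow. Consequently $RM\cap E(v)\subseteq S(J)$ and $S(J)\setminus RM\subseteq E(v)$. The lens $tM\cap(v+tM)$ is symmetric about $v/2$, and $tM\cap E(v)$ is one of the halves into which $B(v)$ divides it. Therefore
\begin{equation}\label{eq:A}
A_t(J,R)=\begin{cases}\frac12\area\big(tM\cap(v+tM)\big), & \text{if } t\leq R,\\[2pt]
A_R(J,R)+(t^2-R^2)\,\omega(J), & \text{if } t\geq R.\end{cases}
\end{equation}

The next lemma plays the role of the exchange inequality in Dowker's argument.

\begin{lemma}\label{lem:super}
If $J_1,\ldots,J_k$ are nonoverlapping subintervals of $J$, then for all $R,t>0$ we have $\sum_i A_t(J_i,R)\leq A_t(J,R)$.
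\end{lemma}

\begin{proof}
Since $A_t\geq0$, it suffices to consider a splitting of $J=[\alpha,\beta]$ into $[\alpha,\xi]$ and $[\xi,\beta]$. By (\ref{eq:A}), the additivity of $\omega$, continuity and scaling, we may assume that $t<R=1$. For any $z$, the set $C(z)=\bd M\cap\inter(z+tM)$ contains no antipodal pair and has at most two relative boundary points, so it is an open arc or empty. After a translation by $-p(\alpha)$, the open lens belonging to $[\alpha,\beta]$ is the set of points $z$ with $p(\beta),p(\alpha+\pi)\in C(z)$, or equivalently, with $p([\beta,\alpha+\pi])\subseteq C(z)$. In the same way, translates of the other two lenses are given by the conditions $p([\xi,\alpha+\pi])\subseteq C(z)$ and $p([\beta,\xi+\pi])\subseteq C(z)$. Each of these implies the first condition. They exclude each other, because $p(\xi)$ and $p(\xi+\pi)$ are antipodal.
\end{proof}

\begin{lemma}\label{lem:lattice}
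Let $R>0$ and $\theta_0\leq\theta_1\leq\theta_2\leq\theta_3=\theta_0+\pi$, where each $J_i=[\theta_i,\theta_{i+1}]$ is shorter than $\pi$. Let $L$ be the lattice generated by the vectors $v_i=R\big(p(\theta_i)+p(\theta_{i+1})\big)$, $i=0,1,2$. Then for all $t>0$,
\[
\area(tM)-\cov(L,t)=2\sum_{i=0}^2A_t(J_i,R).
\]
Furthermore, every point of the plane can be joined to a point of $\pm Rp(\theta_0)+L$ by a path along which $d(\cdot,L)$ does not decrease. In particular, $L+RM=\R^2$.
\end{lemma}

\begin{proof}
The centrally symmetric, possibly degenerate hexagon $H$ with vertices $\pm Rp(\theta_i)$ tiles the plane under $L$, and its vertices belong to $\pm Rp(\theta_0)+L$. The Voronoi cell $V=\{z:\|z\|=d(z,L)\}$ is closed and has area $\det L=\area(H)$. It is contained in the union $V'$ of the sets $\pm\big(S(J_i)\setminus E(v_i)\big)$, taken over the nondegenerate $J_i$.

By (\ref{eq:A}), $A_R(J_i,R)$ is the area of the cap cut off from $RM$ by the corresponding side of $H$. So $S(J_i)\setminus E(v_i)$ has the same area as the triangle $S(J_i)\cap H$, and $\area(V')=\area(V)$. As $V'$ is the closure of its interior, $V=V'$. The formula follows, since $\cov(L,t)=\area(V\cap tM)$. To obtain the path from a point of $V$, move radially outward to a bisector, and then along it, away from its midpoint, to a vertex of $H$.
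\end{proof}

\subsection{The overlap of finitely many disks}

We call a finite set $X$ \emph{generic} if no two of its points are at distance $2$, no four of them lie on a circle, and whenever three of them lie on a circle, its radius is not $1$ and no two of the three are antipodal on it. If the points are chosen one by one, each has to avoid only a set of measure zero. So generic sets are dense.

Let $X$ be a generic set of $n\geq 2$ points. A point $c$ is a \emph{node} if $d(c,X)=1$ and $c$ has two nearest points in $X$. It is an \emph{inner vertex} if $d(c,X)<1$ and it has three nearest points. There are finitely many points of both kinds. The nearest points $x,x'$ of a node $c$ can be labelled so that $c-x=p(\alpha)$ and $x'-c=p(\beta)$ with $0<\beta-\alpha<\pi$. We set $J(c)=[\alpha,\beta]$. Modulo $\pi$, this is the interval of directions in the angle left uncovered by $X+M$ at $c$. Finally, $\bd(X+M)$ consists of arcs of unit circles, and we denote by $\omega_0$ the total area of the sectors that they subtend at their centers.

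\begin{lemma}\label{lem:overlap}
Let $k$ be the number of inner vertices. Then
\begin{equation}\label{eq:count1}
n\area(M)=\omega_0+\sum_{c}\omega(J(c))+\frac k2\area(M),
\end{equation}
where $c$ runs over the nodes. Moreover, there are lattices $L_1,\ldots,L_k$ with $L_j+M=\R^2$ such that for all $0<t\leq1$,
\begin{equation}\label{eq:overlap}
n\area(tM)-\area(X+tM)\geq\sum_cA_t(J(c),1)+\frac12\sum_{j=1}^k\big(\area(tM)-\cov(L_j,t)\big).
\end{equation}
\end{lemma}

\begin{proof}
The Voronoi cell of $x\in X$ is star-shaped about $x$. Consider the rays from $x$ that leave the cell within distance $1$, and let $T_x$ be the union of their parts outside the cell. Set $\Phi(t)=\sum_{x\in X}\area\big(T_x\cap(x+tM)\big)$. For $t\leq1$, this is the left-hand side of (\ref{eq:overlap}). For $t\geq1$, it differs from $t^2(n\area(M)-\omega_0)$ by a constant.

For a pair $x,x'\in X$, let $v=x'-x$, and let $e$ be the set of points $z$ with $\|z-x\|=\|z-x'\|=d(z,X)\leq1$. The relative boundary of $e$ in $x+B(v)$ consists of nodes and inner vertices, so $e$ has finitely many components $x+b([s_1,s_2])$. Such a component contributes the shadow of $b([s_1,s_2])$ to $T_x-x$, and the shadow of $b([-s_2,-s_1])$ to $x'-T_{x'}$. For $s\geq0$, let $\varphi(s)$ be the area of the part of $tM$ in the shadow of $b([-s,s])$, and let $\varphi(-s)=-\varphi(s)$. Then the component contributes $\varphi(s_2)-\varphi(s_1)$ to $\Phi(t)$.

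In other words, each endpoint $c$ of a component contributes $\pm A_t(J,R)$, where $R=d(c,X)$ and $S(J)$ is spanned by $c-x$ and $x'-c$. The sign is positive if and only if the distance from $x$ decreases as we enter $e$ from $c$. In particular, a node $c$ contributes $A_t(J(c),1)$.

Let $c$ be an inner vertex with nearest points $x_1,x_2,x_3$. Put $a_i=c-x_i$, and let $\nu_i$ be the gradient of the norm at $a_i$. The points $\nu_i$ are not collinear. Thus the set $e$ of the pair $x_1,x_2$ leaves $c$ in the direction $\delta$ given by $\langle\nu_1,\delta\rangle=\langle\nu_2,\delta\rangle<\langle\nu_3,\delta\rangle$. Here $\langle\nu_1,\delta\rangle\neq0$, as $\nu_1\neq\pm\nu_2$. So the sign for this pair is negative exactly if the line through $\nu_1$ and $\nu_2$ separates $\nu_3$ from $o$, that is, if $a_3$ lies in the cone spanned by $a_1$ and $a_2$. The same holds for the other two pairs.

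\emph{Case 1}, the vectors $a_i$ do not lie in a half plane bounded by a line through $o$. Then all three signs are positive, and modulo $\pi$ the three intervals are as in Lemma~\ref{lem:lattice}. Hence $c$ contributes $\frac12(\area(tM)-\cov(L,t))$ for the lattice $L$ of that lemma.

\emph{Case 2}, after relabelling, $a_i=Rp(\theta_i)$ with $\theta_1<\theta_2<\theta_3<\theta_1+\pi$. Then $c$ contributes
\[
A_t([\theta_2,\theta_1+\pi],R)+A_t([\theta_3,\theta_2+\pi],R)-A_t([\theta_3,\theta_1+\pi],R).
\]
By Lemma~\ref{lem:super}, this is at least $A_t([\theta_2,\theta_3],R)+A_t([\theta_3,\theta_2+\pi],R)$. By Lemma~\ref{lem:lattice}, applied with one degenerate interval, the latter sum is $\frac12(\area(tM)-\cov(L,t))$ for a lattice $L$ independent of $t$.

In both cases $L+M=\R^2$, because $R<1$. This proves (\ref{eq:overlap}). In both cases the signed sum of the three values of $\omega$ is $\frac12\area(M)$. Thus (\ref{eq:count1}) follows from (\ref{eq:A}) by comparing the coefficients of $t^2$ in $\Phi(t)$ for $t\geq1$.
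\end{proof}

\section{Results about the uncovered region}\label{sec:uncovered}

We consider regions bounded by three concave curves, each curved at most as much as a unit circle. As we go around such a region clockwise, the tangent line turns counterclockwise, both along the sides and across the angles at the corners, by a total of $\pi$. At each corner the direction of motion along this line is reversed. This leads to the following definition.

\begin{definition}\label{defn:pseudo}
A \emph{pseudo-triangle} is a curve $\gamma:\R\to\R^2$ together with a nondecreasing function $\theta:\R\to\R$, both continuous and piecewise $C^1$, such that $\gamma(s+6)=\gamma(s)$, $\theta(s+6)=\theta(s)+\pi$, and the following hold for all $i\in\Z$.
\begin{itemize}
\item[(P1)] $\gamma$ is constant on $[2i-1,2i]$. We call the interval $\theta([2i-1,2i])$, taken modulo $\pi$, a \emph{corner}.
\item[(P2)] On $[2i,2i+1]$, called \emph{side $i$}, we have $\gamma'=(-1)^i\ell\,u(\theta)$ with a function $\ell>0$ satisfying $\ell\geq\mu(\theta)\theta'$.
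\item[(P3)] If $s<s'$ are interior points of different sides, then $\theta(s)<\theta(s')$.
\end{itemize}
Side $i$ is \emph{round} if $\gamma-(-1)^ip(\theta)$ is constant on it. We denote by $\Delta(\gamma)$ the bounded open set of points $z$ not on $\gamma$ with winding number $\wind(\gamma,z)\neq0$.
\end{definition}

\subsection{Decomposition into pseudo-triangles}

We keep the notation of Section~\ref{sec:covered}, and set $Z=\inter(\Omega)\setminus(X+M)$.

\begin{lemma}\label{lem:decomposition}
The set $Z$ can be cut by finitely many segments into $m=2n-2-k$ regions $\Delta(\gamma_1),\ldots,\Delta(\gamma_m)$, where the $\gamma_j$ are pseudo-triangles whose nondegenerate corners are obtained by subdividing the intervals $J(c)$ of the nodes.
\end{lemma}

\begin{proof}
Call a segment a \emph{chord} if its relative interior lies in $Z$, and each of its endpoints is a node or a point where it is tangent to a circle $x+\bd M$, $x\in X$. There are finitely many chords. Cut $Z$ along a maximal family of chords with disjoint relative interiors, and let $F$ be one of the resulting regions. Let $\widehat F$ be the compact surface obtained by attaching to $F$ its boundary walks, so that a chord with $F$ on both sides is attached twice.

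The boundary of $\widehat F$ consists of segments and of arcs of unit circles that are concave with respect to $F$. Its interior angle is at most $\pi$ everywhere, and we call the points where it is less than $\pi$ \emph{tips}. A tip with positive angle lies at a node. At a tip with zero angle a segment is tangent to an arc, so no segment running in $F$ ends there. Traversed clockwise, the outer boundary walk has total turning $-2\pi$. A tip with angle $\alpha$ contributes $\alpha-\pi$ to this, and an arc contributes a positive amount. Hence this walk has at least three tips.

Suppose that it has at least four tips, or that $F$ is not simply connected. In the first case take a shortest path in $\widehat F$, in Euclidean length, between two nonconsecutive tips of the outer walk. In the second case take a shortest noncontractible loop based at one of these tips. This curve is locally shortest, so it neither passes through a tip nor turns back along the boundary. Therefore it is not contained in the boundary, and it contains a maximal open segment lying in $F$. An endpoint of this segment is either a tip, and hence a node, or a smooth boundary point. In the latter case the segment is tangent to the boundary, since otherwise the curve could be shortened. The boundary edge leaving in the direction of the segment must then be an arc. Thus we have found a new chord, contradicting maximality.

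So $F$ is simply connected and has three tips. We parametrize its boundary clockwise, pausing at each tip while the tangent line turns across the interior angle. This gives a pseudo-triangle $\gamma$ with $\Delta(\gamma)=F$. Indeed, $\ell=\mu(\theta)\theta'$ on the arcs, $\theta'=0$ on the segments, and (P3) holds since two segments never form a tip with zero angle. Every node $c$ lies in $\inter(\Omega)$, and the corners at $c$ subdivide $J(c)$.

It remains to count the regions. Along each $\gamma_j$ the vector $p(\theta)$ sweeps out half of $M$, and it moves only on arcs and at nodes. The arcs involved are those of $\bd(X+M)$, except the arcs of $\bd\Omega$, whose sectors have total area $\area(M)$. Hence
\[
\frac m2\area(M)=\omega_0-\area(M)+\sum_c\omega(J(c)),
\]
and (\ref{eq:count1}) gives $m=2n-2-k$.
\end{proof}

\subsection{Finding a lattice gap in a pseudo-triangle}

For a pseudo-triangle $\gamma$ and a point $z$, the formula
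\[
h_z(\theta(s))=u(\theta(s))\wedge(z-\gamma(s))
\]
defines a continuous function $h_z$ on $\R$, because the right-hand side is constant wherever $\theta$ is. It satisfies $h_z(\theta+\pi)=-h_z(\theta)$, and its zeros correspond to the tangent lines through $z$.

\begin{lemma}\label{lem:winding}
If $z$ is not on $\gamma$, then $h_z$ changes sign at each of its zeros, and it has $1-2\wind(\gamma,z)$ zeros modulo $\pi$. In particular, $\wind(\gamma,z)\leq0$, and $z\in\Delta(\gamma)$ if and only if $h_z$ has at least three zeros modulo $\pi$.
\end{lemma}

\begin{proof}
Let $(\xi(s),\eta(s))$ be the vector $z-\gamma(s)$ rotated by $-\theta(s)$. Then $\eta=h_z(\theta)$ and $\eta'=-\xi\theta'$. Since $\xi\neq0$ wherever $\eta=0$, the function $h_z$ is strictly monotone near each zero, and there $(\xi,\eta)$ crosses the first coordinate axis clockwise. During one period this vector turns by $2\pi\wind(\gamma,z)-\pi$, which gives the number of crossings.
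\end{proof}

\begin{lemma}\label{lem:rounding}
For every pseudo-triangle $\gamma$ there is a pseudo-triangle $\gamma^*$ with three round sides such that $\Delta(\gamma^*)\subseteq\cl\Delta(\gamma)$, and each corner of $\gamma^*$ is either degenerate or contained in the corresponding corner of $\gamma$.
\end{lemma}

\begin{proof}
We construct a pseudo-triangle $\widetilde\gamma$ with the last two properties whose side $0$ is round, and whose other sides are subarcs of the corresponding sides of $\gamma$. Replacing $(\gamma(s),\theta(s))$ by $(\gamma(s+2),\theta(s+2)+\pi)$ permutes the sides cyclically, so three applications of the construction prove the lemma.

Write $u_s=u(\theta(s))$, and let $\Gamma(s)=\gamma(s)-p(\theta(s))$ for $-2\leq s\leq3$. On this interval $\theta$ varies by at most $\pi$. By (P1) and (P2) there is a function $w\geq0$ such that
\begin{equation}\label{eq:Gamma}
\Gamma'(s)=w(s)u_s \ \text{ on } [0,1],\qquad \Gamma'(s)=-w(s)u_s \ \text{ on } [-2,0]\cup[1,3].
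\end{equation}
By (P3), $\theta(1)-\theta(0)<\pi$. If $\Gamma(0)=\Gamma(1)$, then $w=0$ on $[0,1]$ and side $0$ is already round. So we may assume that $\Gamma(1)-\Gamma(0)$ is a positive multiple of $u_*=u(\theta_*)$, where $\theta(0)\leq\theta_*\leq\theta(1)$.

\emph{Step 1}, finding the center of the new side. We claim that
\begin{equation}\label{eq:ends}
u_a\wedge\big(\Gamma(3)-\Gamma(a)\big)<0,\qquad u_b\wedge\big(\Gamma(b)-\Gamma(-2)\big)>0
\end{equation}
for all $a\in[-2,0]$ and $b\in[1,3]$. Since $\gamma(3)=\gamma(-2)$, we have
\[
\Gamma(3)-\Gamma(a)=\int_{-2}^{\min\{a,-1\}}\ell(s)u_s\,ds-\int_{\theta(a)}^{\theta(3)}\mu(\vartheta)u(\vartheta)\,d\vartheta .
\]
Applying $u_a\wedge{}$ to the first integral gives a nonpositive number. For the second it gives a positive number, because $0<\theta(3)-\theta(a)\leq\pi$ by (P3). The other inequality follows in the same way from
\[
\Gamma(b)-\Gamma(-2)=\int_{\max\{b,2\}}^{3}\ell(s)u_s\,ds-\int_{\theta(-2)}^{\theta(b)}\mu(\vartheta)u(\vartheta)\,d\vartheta .
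\]

By (\ref{eq:Gamma}), the function $u_*\wedge\Gamma$ is nondecreasing on $[-2,0]$, nonincreasing on $[1,3]$, and has equal values at $0$ and $1$. Hence the pairs $(a,b)\in[-2,0]\times[1,3]$ at which it has equal values form a connected set. This set contains $(0,1)$, and also a pair with $a=-2$ or $b=3$. On it we have $\Gamma(b)-\Gamma(a)=\kappa u_*$, with $\kappa$ continuous and $\kappa(0,1)>0$. As $u_a\wedge u_*\geq0\geq u_b\wedge u_*$, (\ref{eq:ends}) shows that $\kappa<0$ whenever $a=-2$ or $b=3$. Therefore there are $a\in(-2,0]$ and $b\in[1,3)$ with
\[
\Gamma(a)=\Gamma(b)=:y.
\]

By (P3), $\theta(b)<\theta(a+6)=\theta(a)+\pi$. We also have $\theta(a)<\theta(b)$. Otherwise (P3) would give $a\geq-1$ and $b\leq2$, so $\Gamma$ would be constant on $[a,0]$ and on $[1,b]$, contrary to $\Gamma(0)\neq\Gamma(1)$.

Let $K=[\theta(a),\theta(b)]$. We obtain $\widetilde\gamma$ by replacing $\gamma([a,b])$ with the arc $y+p(K)$, which has the same endpoints and the same values of $\theta$ at them. After reparametrization $\widetilde\gamma$ is a pseudo-triangle with round side $0$, and its other sides are nondegenerate subarcs of the old ones. The corner preceding side $0$ is $\theta([-1,a])$ if $a\geq-1$, and it is degenerate otherwise. The corner following side $0$ is treated likewise, and the third corner is unchanged.

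\emph{Step 2}, comparing the tangent lines. We show that
\begin{equation}\label{eq:support}
u_s\wedge(\Gamma(s)-y)\geq0\quad\text{for all } s\in[a,b].
\end{equation}
For $s\in[a,0]$ this follows from $\Gamma(s)-y=-\int_a^sw(\tau)u_\tau\,d\tau$, and for $s\in[1,b]$ from $\Gamma(s)-y=\int_s^bw(\tau)u_\tau\,d\tau$. For $s\in[0,1]$, (\ref{eq:Gamma}) gives
\[
u_i\wedge(\Gamma(s)-y)\geq u_i\wedge(\Gamma(i)-y)\geq0\qquad(i=0,1),
\]
and $u_s$ is a nonnegative combination of $u_0$ and $u_1$.

\emph{Step 3}, containment. Let $z\in\Delta(\widetilde\gamma)$ be a point not on $\gamma$, and let $h$ and $\widetilde h$ be the functions $h_z$ belonging to $\gamma$ and $\widetilde\gamma$. They agree outside $K+\pi\Z$. On $K$ we have $\widetilde h(\vartheta)=u(\vartheta)\wedge(z-y-p(\vartheta))$, and thus $\widetilde h''+\widetilde h=\mu>0$. Also, $\widetilde h\geq h$ on $K$ by (\ref{eq:support}).

Let $\alpha<\beta$ be consecutive zeros of $\widetilde h$. By Lemma~\ref{lem:winding}, $\beta-\alpha<\pi$. We claim that $h$ has the sign of $\widetilde h$ somewhere in $(\alpha,\beta)$. This is clear unless $(\alpha,\beta)\subseteq K+\pi\Z$. In that case, as $K$ is shorter than $\pi$, we may assume that $(\alpha,\beta)\subseteq K$. Then
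\[
\widetilde h'(\beta)\sin(\beta-\alpha)=\int_\alpha^\beta\big(\widetilde h''+\widetilde h\big)(\vartheta)\sin(\vartheta-\alpha)\,d\vartheta>0,
\]
where $\widetilde h'(\beta)$ is the left derivative. So $h\leq\widetilde h<0$ on $(\alpha,\beta)$, which proves the claim.

It follows that $h$ has at least as many zeros modulo $\pi$ as $\widetilde h$, and $z\in\Delta(\gamma)$ by Lemma~\ref{lem:winding}. Since $\Delta(\widetilde\gamma)$ is open and the curve $\gamma$ is nowhere dense, $\Delta(\widetilde\gamma)\subseteq\cl\Delta(\gamma)$.
\end{proof}

\begin{lemma}\label{lem:model}
For every pseudo-triangle $\gamma$ with corners $J_0,J_1,J_2$ there is a lattice $L$ such that
\begin{align}
\area(tM)-\cov(L,t)&\leq2\sum_{i=0}^2A_t(J_i,1) &&\text{for } 0<t\leq1,\label{eq:model1}\\
\unc(L,t)&\leq2\area\{z:z+(t-1)M\subseteq\cl\Delta(\gamma)\} &&\text{for } t>1.\label{eq:model2}
\end{align}
\end{lemma}

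\begin{proof}
The quantity $A_t(J,1)$ vanishes for degenerate $J$, and it is monotone in $J$ by Lemma~\ref{lem:super}. So by Lemma~\ref{lem:rounding} we may assume that $\gamma=y_i+(-1)^ip(\theta)$ on side $i$, where $y_{i+3}=y_i$. If $J_i=\theta([2i-1,2i])=[\alpha,\beta]$, then $y_{i-1}-y_i=(-1)^i(p(\alpha)+p(\beta))$. Thus the three centers are distinct, and by (\ref{eq:A}),
\begin{equation}\label{eq:lens}
2A_t(J_i,1)=\area\big((y_{i-1}+tM)\cap(y_i+tM)\big)\quad\text{for } t\leq1.
\end{equation}

We first find a point of $\Delta(\gamma)$ outside the three disks $y_i+M$. Let $q=\gamma(1/2)$. The disk $y_1+M$ lies in the half plane $\{x:u(\theta(2))\wedge(x-\gamma(1))\leq0\}$, whereas
\[
u(\theta(2))\wedge(q-\gamma(1))=\int_{1/2}^1\ell(s)\sin\big(\theta(2)-\theta(s)\big)\,ds>0 .
\]
So $q\notin y_1+M$. The line through $\gamma(0)$ with direction $u(\theta(-1))$ shows similarly that $q\notin y_{-1}+M$. Hence near $q$ the curve consists of side $0$ only. The winding number just outside $y_0+M$ is one less than just inside, so it is negative by Lemma~\ref{lem:winding}. This gives the required point.

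The function $\min_i\|z-y_i\|$ is at most $1$ on $\gamma$. Therefore its maximum $R$ over $\cl\Delta(\gamma)$ exceeds $1$, and is attained at a point $c\in\Delta(\gamma)$. Put $a_i=c-y_i$, and consider the gradients $\nu_i$ of the norm at those $a_i$ whose norm is $R$. If some $\delta\neq o$ satisfied $\langle\nu_i,\delta\rangle\geq0$ for all of them, then by strict convexity a small move of $c$ in the direction $\delta$ would increase the minimum. Hence all three vectors $a_i$ have norm $R$, and they do not lie in a closed half plane bounded by a line through $o$.

So the points $a_i$ alternate with the points $-a_i$ on $\bd(RM)$. Let $L$ be the lattice that Lemma~\ref{lem:lattice} assigns to these six points. Its three generating vectors are, up to sign, the differences $a_i-a_{i-1}=y_{i-1}-y_i$. Now Lemma~\ref{lem:lattice}, (\ref{eq:A}) and (\ref{eq:lens}) give (\ref{eq:model1}).

Let $Y=y_0+L$ and $U=\{z:d(z,Y)>1\}$. As $Y$ contains all the $y_i$, the set $U$ is disjoint from $\gamma$. Hence a connected subset of $U$ containing $c$ lies in $\Delta(\gamma)$. Let $d(z,Y)>t>1$. By Lemma~\ref{lem:lattice}, a translation by a vector of $L$, possibly combined with the reflection about $y_0$, carries $z$ to a point $z'$ that can be joined to $c$ within $U$. We also have $z'+(t-1)M\subseteq U$, and so $z'+(t-1)M\subseteq\Delta(\gamma)$. Thus, modulo $L$, the complement of $Y+tM$ is covered by the set on the right-hand side of (\ref{eq:model2}) and its reflection, which proves (\ref{eq:model2}).
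\end{proof}

\section{Proof of Theorem~\ref{thm:comparison}}\label{sec:proof}

By scaling, we may take $\rho=1$. Assume first that $\bd M$ is $C^2$ with positive curvature and that $X$ is generic. Take the $k$ lattices of Lemma~\ref{lem:overlap}, and the $2n-2-k$ lattices that Lemma~\ref{lem:model} assigns to the pseudo-triangles of Lemma~\ref{lem:decomposition}.

Let $t\leq1$. By Lemma~\ref{lem:super}, the sum of $A_t(J,1)$ over all corners $J$ of all pseudo-triangles is at most $\sum_cA_t(J(c),1)$. So (\ref{eq:overlap}) and (\ref{eq:model1}) give
\[
n\area(tM)-\area(X+tM)\geq\frac12\sum_{j=1}^{2n-2}\big(\area(tM)-\cov(L_j,t)\big),
\]
which is (\ref{eq:cov}).

Let $t>1$. For the first $k$ lattices, $\unc(L_j,t)=0$. The sets $\cl\Delta(\gamma_j)$ are nonoverlapping subsets of $\Omega$ disjoint from $X+\inter M$. Hence $z+(t-1)M\subseteq\cl\Delta(\gamma_j)$ implies $d(z,X)\geq t$, and summing (\ref{eq:model2}) gives (\ref{eq:unc}). The case $t=1$ follows by continuity.

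In the general case, choose $o$-symmetric convex disks $M_i\to M$ with $C^2$ boundaries of positive curvature, and $n$-point sets $X_i\to X$ generic with respect to $M_i$. Let $L_j^i$ be the corresponding lattices. For a sufficiently large fixed $t$, the left-hand side of (\ref{eq:unc}) vanishes for every $i$. Thus the lattices have uniformly bounded covering radii, and so they have uniformly bounded bases. Passing to a subsequence, we may assume that these bases converge for every $j$.

If the limit is a basis, let $L_j$ be the lattice that it generates. Then the quantities $\cov$ and $\unc$ of $L_j^i$ with respect to $M_i$ tend to those of $L_j$ with respect to $M$. Otherwise $\det L_j^i\to0$, so both quantities tend to $0$. In this case let $L_j$ be any lattice with $L_j+M=\R^2$. It satisfies $\cov(L_j,t)\geq0$, and $\unc(L_j,t)=0$ for $t\geq1$. The remaining terms of (\ref{eq:cov}) and (\ref{eq:unc}) depend continuously on $M$ and $X$, and so both inequalities hold for $L_1,\ldots,L_{2n-2}$. \qed

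\section{A theorem of Bezdek and L\'angi}\label{sec:soft}

Let $\{x+M:x\in X\}$ be a packing, and let $t>1$. Its \emph{soft density}, with soft parameter $t-1$, is the proportion of the plane covered by the enlarged disks:
\[
\sigma_t(X)=\limsup_{R\to\infty}\frac{\area\big((X+tM)\cap R\BB^2\big)}{\area(R\BB^2)}.
\]
Bezdek and L\'angi \cite{BL1} showed that it is maximal for a lattice packing if $M$ has threefold rotational symmetry. This assumption can be dropped.

\begin{theorem}\label{thm:soft}
For any $o$-symmetric convex disk $M$ and any $t>1$, the largest soft density of a packing of translates of $M$ is attained by a lattice packing.
\end{theorem}

\begin{proof}
Let $\sigma$ be the supremum of $\sigma_t(L)=\cov(L,t)/\det L$ over the packing lattices $L$ of $M$. Since $\cov(L,t)\leq\area(tM)$, it is attained by Mahler's compactness theorem.

Given a packing with centers $X$ and a large $R$, let $X_R=X\cap(R\BB^2+tM)$. We may assume that $n=\card X_R\geq2$. Apply Theorem~\ref{thm:comparison} to $X_R$ with $\rho=t$. At radius $1$, the left-hand side of (\ref{eq:cov}) is $n\area(M)$. This forces $\cov(L_j,1)=\area(M)$ for every $j$, so all the $L_j$ are packing lattices. Consequently $(1-\sigma)\cov(L_j,t)\leq\sigma\unc(L_j,t)$. Writing $C=\area(X_R+tM)$ and using (\ref{eq:cov}) and (\ref{eq:unc}) at radius $t$, we obtain
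\[
(1-\sigma)\big(C-\area(tM)\big)\leq\sigma\big(\area(\Omega)-C\big).
\]
Thus $C\leq\sigma\area(\Omega)+\area(tM)$. As $\Omega\subseteq R\BB^2+2tM$, letting $R\to\infty$ gives $\sigma_t(X)\leq\sigma$.
\end{proof}

\section{An additional remark}\label{sec:remark}

If $X+M$ is a packing of $n$ disks, then Theorem~\ref{thm:comparison} with $\rho=1$ again produces packing lattices, and (\ref{eq:unc}) at $t=1$ yields
\[
\area(\conv(X)+M)\geq\area(M)+(n-1)\min\{\det L: L+M \text{ is a packing}\}.
\]
This is a finite packing inequality of the type proved by Rogers \cite{Rogers}, and Theorem~\ref{thm:comparison} may be viewed as its extension to arbitrary point sets and all radii.

The symmetry of $M$ is used throughout our proof, most visibly when the second gap of a lattice is obtained by reflecting the first. We do not know whether (\ref{eq:limit}) holds when distance is measured by a nonsymmetric convex disk. For a function $f$ with a single jump this would imply that the translative and lattice covering densities of every convex disk are equal, which to our knowledge is open.

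\end{document}
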